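\documentclass[11pt]{amsart}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BL}{\mathbb{L}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\PT}{\mathrm{PT}}
\newcommand{\VW}{\mathrm{VW}}
\newcommand{\DT}{\mathsf{DT}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sw}{\mathsf{w}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
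\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Wt}{Wt}

\begin{document}
\title[Refined BPS and Vafa--Witten invariants]{Refined BPS invariants, Vafa--Witten invariants, and stable pairs on local del Pezzo surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a closed formula for the refined stable pair invariants of a local del Pezzo surface in terms of the moduli of torsion-free semistable sheaves on the surface. For $\BP^2$ it expresses the refined BPS invariants, defined by the perverse filtration, through refined Vafa--Witten invariants. This holds in all degrees and all cohomological degrees, and the asymptotic product formula of Kononov--Pi--Shen is the rank one term. We show that ranks less than $r$ suffice in degrees $d\leq 3r^2$. We also invert the formula, so that the two theories determine each other.
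\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

The ground field is $\BC$ throughout.

\subsection{The asymptotic product formula}
Let $M_{d,\chi}$ be the moduli space of stable 1-dimensional sheaves on $\BP^2$ of degree $d$ and Euler characteristic $\chi$ prime to $d$. The support map to the space of plane curves has base and fiber of dimensions
\[
N=\tfrac12 d(d+3),\qquad g=\tfrac12(d-1)(d-2).
\]
Its perverse filtration defines the refined BPS invariants of local $\BP^2$ \cite{MT,KPS},
\[
n_d^{i,j}=\dim \mathrm{Gr}^P_iH^{i+j}(M_{d,\chi},\BQ),\qquad F_d(q,t)=\sum_{i,j}n_d^{i,j}q^it^j,
\]
which do not depend on $\chi$ \cite{MS}. Kononov, Pi and Shen \cite{KPS} conjectured that $F_d$ agrees in the range $i+j\leq 2d-4$ with
\[
H(q,t)=\prod_{i\geq0}\frac{1}{(1-q^{i+2}t^i)(1-q^{i+2}t^{i+2})(1-q^it^{i+2})}.
\]
This was proved by Pi--Shen--Si--Zhang \cite{PSSZ}. Zhao has since proved the $P=C$ conjecture in all cohomological degrees \cite{Z2}, as well as the correspondence with stable pairs \cite{Z1}. The latter reads
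\begin{equation}\label{GVPT}
1+\sum_{d\geq1}\sum_{n}\PT_{d,n}(t)\,q^n(-Q)^d
=\mathsf S^\bullet\Big(\sum_{d\geq1}(-1)^d\,\frac{q^{1-g}t^{-N}F_d(q,t)}{(1-qt)(1-q/t)}\,Q^d\Big).
\end{equation}
Here $\PT_{d,n}$ is the refined stable pair invariant and $\mathsf S^\bullet$ is the plethystic exponential; see Section \ref{norm} for the normalization.

The product $H(q,t)$ accounts for cohomological degrees up to $2d-4$, out of $2d^2+2$. Up to two factors it is G\"ottsche's series \cite{Go} for the Hilbert schemes of points on $\BP^2$, that is, for sheaves of rank one. We show that it is the first term of an exact expansion, whose other terms come from sheaves of higher rank.

\subsection{The exact formula}\label{exact}
Let $S$ be a del Pezzo surface with canonical bundle $\omega$, and put $\kappa=K_S^2$ and $X=\mathrm{Tot}(\omega)$. For $\gamma\in K_0(S)$ let $\deg\gamma=-K_S\cdot c_1(\gamma)$. If $\rk\gamma>0$, let $\mu(\gamma)=\deg\gamma/\rk\gamma$. We call $\gamma$ a \emph{semistable class} if $\rk\gamma>0$ and the stack $\mathfrak M_\gamma$ of torsion-free $\mu$-semistable sheaves of class $\gamma$ is nonempty. We write
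\[
\langle\alpha,\gamma\rangle=\chi(\alpha,\gamma)-\chi(\gamma,\alpha)=\rk\alpha\,\deg\gamma-\rk\gamma\,\deg\alpha,
\qquad [a]=\frac{t^a-t^{-a}}{t-t^{-1}}.
\]

Let $\sw(-)$ be the weight series (Section \ref{weights}), which is the Poincar\'e polynomial for a smooth projective variety. The \emph{refined Vafa--Witten invariants} $\VW(\gamma)\in\BQ(t)$ are defined, one slope $\mu$ at a time, by
\begin{equation}\label{VWdef}
V_\mu:=1+\sum_{\mu(\gamma)=\mu}t^{\chi(\gamma,\gamma)}\sw(\mathfrak M_\gamma)\,x^\gamma
=\exp\Big(\sum_{\mu(\gamma)=\mu}\frac{\VW(\gamma)}{t-t^{-1}}\,x^\gamma\Big).
\end{equation}
They vanish unless $\gamma$ is a semistable class. If rank and degree are coprime, $\VW(\gamma)$ is the Poincar\'e polynomial of the moduli space $M$ times $t^{-\dim M}$. For their computation see \cite{Go,Yo,Mo,Man,MM}.

The \emph{refined stable pair invariant} $\PT_{\beta,n}(t)$ is the weight series of the vanishing cycle cohomology of the stable pair space $P_n(X,\beta)$ of \cite{PT}. We use the cotangent orientation, as in \cite{Z1}.

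Let $\tau_{\beta,n}\in K_0(S)$ be the class of rank $0$ with $c_1=\beta$ and $\chi=-n$, and let
\[
\sigma_k=[\omega]+[\omega^2]+\dots+[\omega^k]\in K_0(S).
\]
A \emph{polygon of rank $k$} for $(\beta,n)$ is a sequence $\vec\gamma=(\gamma_1,\dots,\gamma_l)$ of semistable classes such that
\begin{enumerate}
\item[(a)] $\gamma_1+\dots+\gamma_l=\sigma_k+\tau_{\beta,n}$;
\item[(b)] $\mu(\gamma_1)\leq\dots\leq\mu(\gamma_l)$;
\item[(c)] if $0<i<l$ and $\gamma_1+\dots+\gamma_i$ has rank $R$, then its degree is strictly greater than that of $\sigma_k-\sigma_{k-R}$.
\end{enumerate}
We put $\vec\gamma\,!=\prod_\mu l_\mu!$, where $l_\mu$ is the number of indices $i$ with $\mu(\gamma_i)=\mu$.

\begin{thm}\label{main}
Let $S$ be a del Pezzo surface, $\beta$ a divisor class of positive degree, and $n\in\BZ$. There are finitely many polygons for $(\beta,n)$, and
\begin{equation}\label{formula}
\PT_{\beta,n}=\sum_{k\geq1}\ \sum_{\vec\gamma\text{ of rank }k}\frac1{\vec\gamma\,!}\prod_{i=1}^l\Big[\chi(\omega^k,\gamma_i)+\sum_{j<i}\langle\gamma_i,\gamma_j\rangle\Big]\VW(\gamma_i).
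\end{equation}
\end{thm}

For $S=\BP^2$, let $Z_d^{(k)}(q,t)$ be the series whose $q^n$-coefficient is the rank $k$ part of \eqref{formula} in degree $d$.

\begin{cor}\label{plane}
The refined BPS invariants of local $\BP^2$ are given by
\[
\mathsf S^\bullet\Big(\sum_{d\geq1}(-1)^d\,\frac{q^{1-g}t^{-N}F_d(q,t)}{(1-qt)(1-q/t)}\,Q^d\Big)=1+\sum_{d\geq1}\sum_{k\geq1}Z_d^{(k)}(q,t)\,(-Q)^d .
\]
The rank one term, as a series in $q$ over $\BQ(t)$, is
\[
Z_d^{(1)}=q^{1-g}\,\frac{t^{-N}H(q,t)+t^{N}H(q,t^{-1})}{(1-qt)(1-q/t)}.
\]
\end{cor}

\begin{rmk}
Conditions (b) and (c) involve only ranks and degrees, so the sum over each $\chi(\gamma_i)$ can be done separately. Thus $\sum_n\PT_{\beta,n}q^n$ is a sum of products of the Vafa--Witten partition functions $\sum\VW(\gamma)z^{-\chi(\gamma)}$ of fixed rank and $c_1$, evaluated at $z=qt$ and at $z=q/t$. This is how singly graded input produces the two gradings of the BPS invariants.
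\end{rmk}

\subsection{Bounded rank and the converse}
Large ranks occur in \eqref{formula} already for $d=1$. If the invariants of lower degree are allowed as input, ranks up to about $\sqrt{d/3}$ are enough.

\begin{thm}\label{lowrank}
Let $r\geq2$ and $3\leq d\leq3r^2$. Then $F_d$ is determined, by the explicit recursion \eqref{rec}, from the $F_{d'}$ with $d'<d$ and the invariants $\VW(\gamma)$ of $\BP^2$ with $\rk\gamma<r$.
\end{thm}

For example, G\"ottsche's formula gives every $n_d^{i,j}$ with $d\leq12$. Together with Yoshioka's rank two results \cite{Yo} it gives every $n_d^{i,j}$ with $d\leq27$.

\begin{thm}\label{converse}
For a del Pezzo surface $S$, each $\VW(\gamma)$ is a polynomial in the invariants $\PT_{\beta,n}$, with coefficients in $\BQ(t)$ that are computed by \eqref{rec} from Riemann--Roch alone. In particular, the refined BPS invariants of local $\BP^2$ and the refined Vafa--Witten invariants of $\BP^2$ determine each other.
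\end{thm}

These results are identities of weight series, and \eqref{formula} has cancellations. We do not obtain a lift to cohomology in the manner of $P=C$.

\subsection{Outline of the proof}
We count sheaves $E$ on $S$ with a section $\omega^k\to E$. Dividing by an injective section lowers the rank by one, and Serre duality turns the count into the same count for $\omega^{k-1}$. In rank zero the count gives stable pairs. This produces a series $\CZ$ in a quantum torus that contains all the $\PT_{\beta,n}$ (Section \ref{sec2}).

We then conjugate $\CZ$ by the series of torsion-free sheaves with slopes greater than $\phi$. The main point, Theorem \ref{vanish}, is that a coefficient of the conjugate vanishes unless its class comes from a convex path lying above a fixed parabola. Theorem \ref{main} follows by letting $\phi\to-\infty$. Theorems \ref{lowrank} and \ref{converse} follow from two finite choices of $\phi$.

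\subsection{Relations to other work}
The closest earlier result is due to Toda \cite{To1}. For numerical invariants of Calabi--Yau 3-folds containing $\BP^2$, he found wall-crossing relations between stable pairs and semistable sheaves on local $\BP^2$. They include a recursion for the unrefined stable pair invariants of local $\BP^2$. The idea of treating all the line bundles $\CO_X(kS)$ at once comes from his work. Theorem \ref{main} is a refined and solved form of such a recursion, valid for every del Pezzo surface, with only sheaves of positive rank as input. The refinement is what gives access to the individual $n_d^{i,j}$.

Theorem \ref{converse} is a local and refined counterpart of the theorem of Feyzbakhsh--Thomas \cite{FT} for compact 3-folds. The weights in \eqref{formula} are those of Kontsevich--Soibelman wall-crossing \cite{KS}, and the physical picture goes back to Denef--Moore \cite{DM} and Aganagic--Schaeffer \cite{AS}. Bousseau \cite{Bou} computed the Betti numbers of $M_{d,\chi}$, that is $F_d(t,t)$, by a scattering diagram. Corrections to the product formula for these Betti numbers are studied in \cite{GW,WY}, and refinements are conjectured in Moreira's appendix to \cite{GW}. Proposition \ref{torsion} is in substance known from \cite{To2,Z1}; we prove the form we need. Theorem \ref{main} does not use \eqref{GVPT}.

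\section{Weight series, the quantum torus, and triples}\label{sec1}

This section fixes notation and records the two results that we take from cohomological Donaldson--Thomas theory.

\subsection{Weight series}\label{weights}
Let $\mathfrak W$ be a stack of finite type with affine diagonal, and $K$ a bounded complex of (monodromic) mixed Hodge modules on it. We set
\[
\sw(\mathfrak W,K)=\sum_{i,j}(-1)^i\dim\mathrm{Gr}^W_jH^i_c(\mathfrak W,K)\,(-t)^j\in\BQ((t^{-1})),
\]
and $\sw(\mathfrak W)=\sw(\mathfrak W,\BQ)$. These are additive, so they make sense for constructible subsets. The half Tate twist $\BL^{1/2}$ has weight series $t$. For an integer-valued constructible function $f$ we write $\int_{\mathfrak W}t^f=\sum_jt^j\sw(f^{-1}(j))$.

\subsection{Sheaves on $S$}
For a class of rank $r>0$ put
\[
\delta(\gamma)=\frac{r\mu(\gamma)^2}{2\kappa}-\ch_2(\gamma)
=\frac1{2r}\Big(\frac{(\deg\gamma)^2}{\kappa}-c_1^2\Big)+\frac1{2r}\big(c_1^2-2r\ch_2\big).
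\]
It is invariant under twisting by $\omega$. For a semistable class, both summands on the right are nonnegative, by the Hodge index theorem and the Bogomolov inequality. Hence $\delta\geq0$, and there are finitely many semistable classes of given rank and degree with bounded $\delta$.

The \emph{slopes} of a coherent sheaf $E$ are the Harder--Narasimhan slopes of $E/E_{\mathrm{tors}}$. Let $\CT_{>\phi}$ (resp.\ $\CT_{\geq\phi}$) be the class of sheaves all of whose slopes are $>\phi$ (resp.\ $\geq\phi$). Both contain all torsion sheaves. Let $E_{>\phi}\subset E$ be the largest subsheaf in $\CT_{>\phi}$.

To bound torsion we use the class $\CF$ of sheaves that have no nonzero torsion subsheaf $G$ with $H^1(G)=0$. Let $\CF_0$ be the class of torsion sheaves in $\CF$. These are pure of dimension one, or zero.

\begin{lem}\label{F}
\begin{enumerate}
\item[(i)] $\CF$ is closed under subsheaves and extensions.
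\item[(ii)] If $0\to\omega^k\to E\to E'\to0$ is exact and $k\geq1$, then $E\in\CF$ if and only if $E'\in\CF$.
\item[(iii)] For fixed $a,c\in\BR$, the sheaves in $\CF\cap\CT_{\geq a}$ with $\rk\leq c$, $\deg\leq c$ and $\chi\geq-c$ form a bounded family.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) holds because $H^1$ is right exact on torsion sheaves.

For (ii), a torsion subsheaf of $E$ embeds in $E'$. Conversely let $G\subset E'$ be torsion with $H^1(G)=0$. As $|-K_S|$ has no fixed component, there is a map $G\to G\otimes\omega^{1-k}$ with 0-dimensional cokernel. So $\Ext^1(G,\omega^k)=H^1(G\otimes\omega^{1-k})^\vee=0$, and $G$ lifts to $E$.

For (iii), the degree of $T=E_{\mathrm{tors}}$ takes finitely many values, as do the ranks and degrees of the Harder--Narasimhan factors of $E/T$. Semistable 1-dimensional sheaves of bounded degree are bounded up to twists by $\omega$, so those with large $\chi/\deg$ have $H^1=0$. Hence $\chi/\deg$ is bounded above on subsheaves of $T$. The Euler characteristics of the factors of $E/T$ are bounded above because $\delta\geq0$. Since $\chi(E)\geq-c$, they and $\chi(T)$ are also bounded below. Now apply \cite[Theorem 3.3.7]{HL} to $T$ and to each factor.
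\end{proof}

\subsection{The quantum torus}
Adjoin a generator $e$ to $K_0(S)$ and extend the skew form by $\langle\gamma,e\rangle=\chi(\gamma)$. Put $e_k=e-\sigma_k$ for $k\geq0$. By Serre duality and induction on $k$,
\begin{equation}\label{ek}
\langle\gamma,e_k\rangle=\chi(\omega^k,\gamma).
\end{equation}
A \emph{framed class} is an element $v=e_k+\tau$ with $k\geq0$ and $\rk\tau=0$. Its \emph{level} is $k$ and its \emph{height} is $\hgt(v)=\deg\tau$. If $\gamma$ has rank $r>0$, then $v-\gamma$ has level $k+r$, and
\begin{equation}\label{height}
\hgt(v-\gamma)=\hgt(v)-r\mu(\gamma)-\tfrac12\kappa r(2k+r+1).
\end{equation}

We multiply monomials by $x^\alpha x^\gamma=t^{\langle\alpha,\gamma\rangle}x^{\alpha+\gamma}$, with coefficients in $\BQ((t^{-1}))$. The monomials $x^{e+\alpha}$ with $\rk\alpha>0$ are set to zero. This is consistent because we only multiply by classes of nonnegative rank. The coefficient of $x^v$ in a series $Z$ is written $Z[v]$.

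Our unframed series are supported in a cone $\{\rk\geq0,\ \deg\geq a\rk\}$. For each rank, degree and lower bound on $\chi$ they have finitely many terms. Such series form a ring, in which a series is invertible if its part of rank and degree zero is $1$. Framed series will be of the form $x^{e_m}$ times such a series, or sums of these that are finite in each coefficient.

For a constructible class of sheaves $\CC\subset\CF\cap\CT_{\geq a}$, Lemma \ref{F}(iii) allows us to define
\[
\sA(\CC)=\int_{E\in\CC}t^{\chi(E,E)}x^{[E]},\qquad
\sN_k(\CC)=\int_{E\in\CC}t^{\chi(E,E)-\chi(\omega^k,E)+2\hom(\omega^k,E)}x^{e_k+[E]}.
\]
If $\Ext^2(E_2,E_1)=0$, the stack of extensions $0\to E_1\to E\to E_2\to0$ has weight series $t^{-2\chi(E_2,E_1)}$. The product of monomials is designed to absorb this factor. The vanishing holds for the steps of the torsion and Harder--Narasimhan filtrations, because $\omega$ has negative degree. Write $V_I$ for the series $\sA$ of torsion-free sheaves with slopes in an interval $I$. We obtain the standard factorizations
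\begin{equation}\label{HN}
V_I=\prod_{\mu\in I}V_\mu\quad(\text{$\mu$ decreasing from left to right}),\qquad
\sA(\CF\cap\CT_{>\phi})=\sA(\CF_0)\,V_{>\phi}.
\end{equation}

\subsection{Triples}\label{triples}
Let $\mathfrak Y$ be a quasi-smooth derived Artin stack, locally of finite type with affine diagonal. Let $\pi:\mathfrak X\to\mathfrak Y$ be its $(-1)$-shifted cotangent stack. The canonical orientation defines a self-dual monodromic mixed Hodge module $\varphi_{\mathfrak X}$, compatible with open immersions and products. We use the following two theorems.
\begin{enumerate}
\item[(DT1)] \emph{Dimensional reduction} \cite{Da,Ki}: $\pi_!\varphi_{\mathfrak X}\simeq\BQ_{\mathfrak Y}\otimes\BL^{-\mathrm{vdim}(\mathfrak Y)/2}$.
\item[(DT2)] \emph{Hyperbolic localization} \cite{KPaS,De}: for the correspondence of graded and filtered points
\[
\mathrm{Grad}\,\mathfrak X\xleftarrow{\ \mathrm{gr}\ }\mathrm{Filt}\,\mathfrak X\xrightarrow{\ \mathrm{ev}\ }\mathfrak X,
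\]
one has $\mathrm{gr}_!\,\mathrm{ev}^*\varphi_{\mathfrak X}\simeq\varphi_{\mathrm{Grad}\,\mathfrak X}\otimes\BL^{\mathrm{Ind}/2}$. Here $\mathrm{Grad}\,\mathfrak X$ is the $(-1)$-shifted cotangent stack of $\mathrm{Grad}\,\mathfrak Y$, and $\mathrm{Ind}$ is the rank of the attracting part of the tangent complex of $\mathfrak X$.
\end{enumerate}

Fix $m\geq0$, and put $L=\omega^m$ and $a=\mu(L)=-\kappa m$. A \emph{pair} $P$ is a map $s:U\otimes L\to E$ with $E\in\CT_{\geq a}$, where $U=\BC$ (\emph{framed}) or $U=0$ (\emph{unframed}). Its class is $e_m+[E]$ or $[E]$ respectively. Let $C(P)$ be the cone of $s$. The derived stack $\mathfrak Y$ of pairs has tangent complex $R\Hom(C(P),E)[1]$. It is quasi-smooth, because
\begin{equation}\label{van}
\Ext^2(L,E)^\vee=\Hom(E,L\otimes\omega)=0\qquad\text{for }E\in\CT_{\geq a}.
\end{equation}
By Serre duality, a point of $\mathfrak X$ is a \emph{triple} $(E,s,\theta)$ with
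\[
\theta\in\Hom(E,C(P)\otimes\omega).
\]

A two-step filtered point of $\mathfrak X$ is an exact sequence of pairs $0\to P_1\to P\to P_2\to0$, together with a class in $H^0$ of the fiber of
\[
R\Hom(E,C(P)\otimes\omega)\to R\Hom(E_1,C(P_2)\otimes\omega).
\]
The target has no negative cohomology by \eqref{van}. So such a class is just an element $\theta$ whose image in $\Hom(E_1,C(P_2)\otimes\omega)$ vanishes. It induces triples $(P_1,\theta_1)$ and $(P_2,\theta_2)$. We then call $(P,\theta)$ an \emph{extension} with this sub and this quotient.

For a set $W$ of triples that is constructible and of finite type in each class $v$, put $\DT(W)=\sum_v\sw(W_v,\varphi_{\mathfrak X})x^v$. The sets used below are constructible by generic flatness and Noetherian induction.

\begin{prop}\label{DT}
\begin{enumerate}
\item[(i)] The framed triples with $E\in\CC$ have $\DT=\sN_m(\CC)$. The unframed ones have $\DT=\sA(\CC)$.
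\item[(ii)] Let $W,W_1,W_2$ be sets of triples and $v$ a framed class. Suppose that the members of $W_v$ are exactly the triples of class $v$ that are extensions with sub in $W_1$ and quotient in $W_2$, and that each is so in only one way. Then $\DT(W)[v]=\big(\DT(W_1)\DT(W_2)\big)[v]$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (i) is (DT1). In (ii), the map $\mathrm{ev}$ from $\mathrm{gr}^{-1}(W_1\times W_2)$ to $W$ is, in class $v$, an equivalence on groupoids of $\BC$-points. So it is an isomorphism after stratification \cite{Br}, and we apply (DT2). To compute the index, extend the Euler form by $\chi(e_m,\gamma)=-\chi(L,\gamma)$ and $\chi(\gamma,e_m)=0$. For classes $v_1,v_2$ of sub and quotient, the attracting and repelling parts of the tangent complex of $\mathfrak Y$ have ranks $-\chi(v_2,v_1)$ and $-\chi(v_1,v_2)$. The index is their difference, which is $\langle v_1,v_2\rangle$ by \eqref{ek}.
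\end{proof}

For a framed triple, $\theta$ induces $\bar\theta:E\to(E/\im s)\otimes\omega$. Call a subsheaf $E'\supset\im s$ \emph{invariant} if $\bar\theta(E')\subset(E'/\im s)\otimes\omega$. Presenting the triple as an extension with framed sub is the same as choosing an invariant $E'\in\CT_{\geq a}$.

\begin{lem}\label{gen}
A framed triple has a smallest invariant subsheaf $E^\circ$. It has a finite filtration whose successive factors are quotients of $\omega^m,\omega^{m-1},\omega^{m-2},\dots$. In particular $E^\circ\in\CT_{\geq a}$. The preimages in $E$ of $(E/E^\circ)_{>\phi}$ and of the largest 0-dimensional subsheaf of $E/E^\circ$ are invariant.
\end{lem}

\begin{proof}
Put $E^0=0$ and $E^1=\im s$, and define $E^{i+1}\supset E^1$ by $E^{i+1}/E^1=\bar\theta(E^i)\otimes\omega^{-1}$. This chain increases and its union is $E^\circ$. Moreover $E^{i+1}/E^i$ is a quotient of $(E^i/E^{i-1})\otimes\omega^{-1}$. Finally $\bar\theta$ induces a map $E/E^\circ\to(E/E^\circ)\otimes\omega$, and any such map preserves the two subsheaves in question.
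\end{proof}

\section{Sections of sheaves and stable pairs}\label{sec2}

\subsection{Overview}
We place a copy of the stable pair series at each level:
\[
\CZ^{(k)}=\sum_{\beta,n}\PT_{\beta,n}\,x^{e_k+\tau_{\beta,n}\otimes\omega^k},\qquad \CZ=\sum_{k\geq0}\CZ^{(k)},
\]
where $\PT_{0,0}=1$. Nonzero effective classes have positive degree, so
\begin{equation}\label{low}
\text{if }\hgt(v)\leq0,\text{ then }\CZ[v]=1\text{ for }v\in\{e_0,e_1,\dots\}\text{ and }\CZ[v]=0\text{ otherwise}.
\end{equation}
In this section we show that $\CZ$ counts sections of sheaves of all ranks on $S$.

\subsection{Torsion sheaves}
Take $m=0$ in Section \ref{triples}. A stable pair on $X$ gives a sheaf $E$ on $S$, a section, and a Higgs field $E\to E\otimes\omega$. Hence it gives a triple. By \cite[Theorem 4.1.3 and Section 4.2.1]{To2} this is an open immersion of $P_n(X,\beta)$ into $\mathfrak X$. By definition of the cotangent orientation, $\PT_{\beta,n}=\sw(P_n(X,\beta),\varphi_{\mathfrak X})$.

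\begin{lem}\label{ADHM}
The stable pairs are exactly the framed triples such that $E$ is pure of dimension one and $E/E^\circ$ is 0-dimensional.
\end{lem}

\begin{proof}
It suffices to show that for such a triple the image $\xi\in\Ext^1(E,\omega)$ of $\theta$ is zero. Then $\theta$ lifts uniquely to a Higgs field, and $E^\circ$ is the image of $\CO_X$.

The class $\xi$ is a section of the pure sheaf $E^D=\CE xt^1(E,\omega)$. So we may complete at a generic point of the support, where the local ring is $R=K[[z]]$ for a field $K$ of characteristic zero. Now $E$ is a finite-dimensional $K$-vector space on which $z$ acts by an operator $Z$, and it is resolved by $z-Z:R\otimes_KE\to R\otimes_KE$. Up to homotopy, $\theta$ is given by $B\in\mathrm{End}_K(E)$ and $j\in\Hom_K(E,K)$ with $[Z,B]=s\circ j$, and $j$ represents $\xi$. The hypothesis says that $s$ generates $E$ under $Z$ and $B$. Hence $j=0$ by \cite[Proposition 2.8]{Na}.
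\end{proof}

\begin{prop}\label{torsion}
For $k\geq0$ we have $\sN_k(\CF_0)=\sA(\CF_0)\,\CZ^{(k)}$.
\end{prop}

\begin{proof}
Let $\mathcal D$ be the class of sheaves $E=(T\otimes\omega^{-k})^D$ with $T\in\CF_0$. The condition defining $\CF_0$ can be tested on saturated subsheaves of a pure sheaf. So by Serre duality $\mathcal D$ consists of the pure sheaves whose nonzero pure quotients $Q$ all satisfy $H^0(Q\otimes\omega^{-k})\neq0$. It is closed under pure quotients and extensions, and it is bounded in each class. We define $\sA(\mathcal D)$ and $\sN_0(\mathcal D)$ as before.

The sheaf of a stable pair lies in $\mathcal D$. Indeed, by Lemma \ref{gen} a nonzero pure quotient $Q$ receives a nonzero map from some $\omega^{-i}$ with $i\geq0$. We precompose it with a general map $\omega^k\to\omega^{-i}$.

Given a framed triple with $E\in\mathcal D$, consider the preimage of the largest 0-dimensional subsheaf of $E/E^\circ$. By Lemmas \ref{gen} and \ref{ADHM}, it is the unique framed sub that is a stable pair and has pure quotient. Proposition \ref{DT} gives
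\[
\sN_0(\mathcal D)=\Big(\sum_{\beta,n}\PT_{\beta,n}\,x^{e+\tau_{\beta,-n}}\Big)\sA(\mathcal D).
\]
Duality $E\leftrightarrow T$ is an isomorphism of moduli stacks. It exchanges $h^0(E),h^1(E)$ with $h^1(T\otimes\omega^{-k}),h^0(T\otimes\omega^{-k})$, so it preserves the exponent $-\chi+2h^0=h^0+h^1$ in the definition of $\sN$. Also $\langle[E],e\rangle=-\langle[T],e_k\rangle$, so it reverses the order of the product. This gives the claim.
\end{proof}

\subsection{Sheaves of arbitrary rank}

\begin{prop}\label{allrank}
For $m\geq0$ and $a=-\kappa m$ we have
\[
\sN_m(\CF\cap\CT_{\geq a})=\sA(\CF_0)\Big(\sum_{k=0}^m\CZ^{(k)}\Big)V_{\geq a}.
\]
\end{prop}

\begin{proof}
Write $\CC=\CF\cap\CT_{\geq a}$. We claim that for $1\leq k\leq m$,
\begin{equation}\label{step}
\sN_k(\CC)=\sN_k(\CF_0)\,V_{\geq a}+\sN_{k-1}(\CC).
\end{equation}
The left side counts maps $s:\omega^k\to E$ with weight $t^{\chi(E,E)-\chi(\omega^k,E)}$. Such a map either factors through $T=E_{\mathrm{tors}}$ or is injective. The maps of the first kind contribute $\sN_k(\CF_0)V_{\geq a}$, since $\Ext^2(E/T,T)=0$.

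A map of the second kind is an extension of $E'=\mathrm{coker}\,s$ by $\omega^k$. By Lemma \ref{F}(ii), and since $\mu(\omega^k)\geq a$, we have $E\in\CC$ if and only if $E'\in\CC$. For fixed $E'$, the stack of extensions has weight series $t^{2\,\mathrm{ext}^2(E',\omega^k)-2\chi(E',\omega^k)}$. We also have
\[
\chi(E,E)-\chi(\omega^k,E)=\chi(E',E')+\chi(E',\omega^k).
\]
By Serre duality the total exponent of $t$ is therefore
\[
\chi(E',E')-\chi(\omega^{k-1},E')+2\hom(\omega^{k-1},E').
\]
As $e_k+[E]=e_{k-1}+[E']$, these maps contribute $\sN_{k-1}(\CC)$. This proves \eqref{step}.

Finally $\sN_0(\CC)=\sN_0(\CF_0)V_{\geq a}$, because the terms of positive rank were set to zero. Now sum \eqref{step} over $k$ and use Proposition \ref{torsion}.
\end{proof}

\section{The vanishing theorem}\label{sec3}

\subsection{Overview}\label{chains}
For $\phi\in\BR$ put
\[
\CZ_\phi=V_{>\phi}^{-1}\,\CZ\,V_{>\phi}.
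\]
For a framed class $v'$ and a sequence $\vec\gamma$ of semistable classes, set
\[
\Wt(v';\vec\gamma)=\frac1{\vec\gamma\,!}\prod_{i=1}^l\big[\langle\gamma_i,v'+\gamma_1+\dots+\gamma_{i-1}\rangle\big]\VW(\gamma_i).
\]
We have $x^\gamma x^v-x^vx^\gamma=(t-t^{-1})[\langle\gamma,v\rangle]x^{v+\gamma}$. So \eqref{VWdef} and \eqref{HN} give
\begin{equation}\label{expand}
\CZ_\phi[v]=\sum_{l\geq0}(-1)^l\sum_{\mu(\gamma_1)\geq\dots\geq\mu(\gamma_l)>\phi}\Wt(v';\vec\gamma)\,\CZ[v'],\qquad v'=v-\sum_i\gamma_i.
\end{equation}
Only classes with $\hgt(v')\geq0$ contribute. By \eqref{height} their level is bounded, so the sum is finite.

A \emph{chain} for a framed class $v=e_k+\tau$ is an expression
\[
v=e_m+\gamma_1+\dots+\gamma_l
\]
with semistable classes of weakly increasing slopes, such that each partial sum $e_m+\gamma_1+\dots+\gamma_i$ has height $\geq0$. We call these partial sums the \emph{vertices}.

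List the slopes $\mu(\gamma_i)$, each $\rk\gamma_i$ times, as $f_{k+1}\geq\dots\geq f_m$, and put
\begin{equation}\label{u}
u_j=\sum_{i=j+1}^m(f_i+\kappa i),\qquad k\leq j\leq m.
\end{equation}
A vertex of level $j$ has height $u_j$. Strictly between two consecutive vertices the second difference of $u_j$ is $-\kappa$, so there $u_j$ exceeds the linear interpolation by at least $\kappa/2$. In particular all $u_j\geq0$. By the definition of $\delta$,
\begin{equation}\label{ch2}
\ch_2(\tau)+\sum_i\delta(\gamma_i)=\frac1{2\kappa}\sum_{j=k+1}^m(f_j^2-\kappa^2j^2).
\end{equation}

\begin{thm}\label{vanish}
Let $v$ be a framed class with $\hgt(v)\geq0$ and $\CZ_\phi[v]\neq0$. Then for every large $m$ there is a chain for $v$ that starts at $e_m$ and has all slopes $\leq\phi$.
\end{thm}

\subsection{An inequality}

\begin{lem}\label{abel}
Let $f_1\geq\dots\geq f_r$ and $g_1\geq\dots\geq g_r$ be real numbers. Suppose that $b_j:=\sum_{i>j}(f_i-g_i)\geq0$ for $0\leq j\leq r$. Then $f_1\leq g_1+b_0$, and
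\[
\sum_{j=1}^r(f_j^2-g_j^2)\leq b_0(2g_1+b_0)-\sum_{j=1}^{r-1}b_j(g_j-g_{j+1}).
\]
\end{lem}

\begin{proof}
We have $f_j-g_j=b_{j-1}-b_j$, which gives the first claim. By summation by parts, the left side of the second equals
\[
b_0(f_1+g_1)-\sum_{j=1}^{r-1}b_j\big((f_j-f_{j+1})+(g_j-g_{j+1})\big).\qedhere
\]
\end{proof}

\subsection{Generated triples}
Fix $\phi$ and $v=e_k+\tau$. We consider the integers $m>k$ with $a=-\kappa m\leq\phi$, and triples for $L=\omega^m$. Call a framed triple \emph{generated} if $E\in\CF$ and $E/E^\circ\in\CT_{>\phi}$.

If a generated triple has class $v$, then $[E]=\sigma_m-\sigma_k+\tau$. List the slopes of $E$ with multiplicity as $f_{k+1}\geq\dots\geq f_m$, and put
\[
g_j=\min(-\kappa j,\phi),\qquad b_j=\sum_{i=j+1}^m(f_i-g_i).
\]

\begin{lem}\label{major}
For a generated triple of class $v$ we have $b_j\geq0$ for $k\leq j\leq m$.
\end{lem}

\begin{proof}
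Let $j<m$, $\nu=g_{j+1}$ and $Q=E/E_{>\nu}$. Let $Q^\circ\subset Q$ be the image of $E^\circ$. The additive function $\deg-\nu\rk$ is nonnegative on torsion sheaves. It is nonnegative on $Q/Q^\circ$, because this sheaf lies in $\CT_{>\phi}$ and $\nu\leq\phi$. By Lemma \ref{gen}, $Q^\circ$ is filtered by torsion sheaves and by line bundles $\omega^i$ with distinct $i\leq m$. Therefore
\[
\sum_{i>j}(f_i-\nu)\ \geq\ \sum_i\min(f_i-\nu,0)\ =\ \deg Q-\nu\rk Q\ \geq\ \sum_{i\leq m}\min(-\kappa i-\nu,0).
\]
In the last sum the terms with $i\leq j$ vanish, and the term with index $i>j$ equals $g_i-\nu$.
\end{proof}

The rank of $E$ grows with $m$. The next lemma shows that the part of slope greater than $\phi$ stays bounded.

\begin{lem}\label{bounded}
The sheaves $E_{>\phi}$, for all $m$ and all generated triples of class $v$, form a bounded family.
\end{lem}

\begin{proof}
The constants below depend only on $v$ and $\phi$. Note that $g_j=-\kappa j$ for all $j\geq-\phi/\kappa$. Let $T=E_{\mathrm{tors}}$. Then
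\[
b_k=c_1-\deg T,\qquad c_1=\deg\tau+\sum_{j>k}(-\kappa j-g_j).
\]
By Lemma \ref{major}, both $b_k$ and $\deg T$ lie in $[0,c_1]$. If $E_{>\phi}$ has rank $\rho$, then
\[
0\leq b_{k+\rho}\leq c_1-\sum_{j=k+1}^{k+\rho}(\phi-g_j),
\]
so $\rho$ is bounded. Lemma \ref{abel} bounds $f_{k+1}$ from above, so $\deg E_{>\phi}$ is bounded. It also gives $\sum_j(f_j^2-\kappa^2j^2)\leq c_2$. Applying $\delta\geq0$ to the factors of $E/E_{>\phi}$, we get
\[
\ch_2(E_{>\phi})\geq\ch_2(E)-\frac1{2\kappa}\sum_jf_j^2\geq\ch_2(\tau)-\frac{c_2}{2\kappa}.
\]
So $\chi(E_{>\phi})$ is bounded below, and Lemma \ref{F}(iii) applies.
\end{proof}

\subsection{Proof of Theorem \ref{vanish}}
Let $G$ be the series $\DT$ of generated triples. Let $Y$ be the series of those with $E_{>\phi}=0$. Put $B=\sA(\CF\cap\CT_{>\phi})$.

\smallskip\noindent\emph{Step 1: removing the quotient of low slope.}
Take a framed triple with $E\in\CF\cap\CT_{\geq a}$, and let $E'$ be the preimage of $(E/E^\circ)_{>\phi}$. By Lemma \ref{gen} it defines a framed sub. This sub is generated, and the quotient is torsion-free with slopes in $[a,\phi]$. It is the only framed sub with these two properties, since every framed sub has the same $E^\circ$. Conversely, the sheaf of any such extension lies in $\CF\cap\CT_{\geq a}$. Hence Proposition \ref{DT} gives $\sN_m(\CF\cap\CT_{\geq a})=G\,V_{[a,\phi]}$. By Proposition \ref{allrank} and \eqref{HN},
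\[
B^{-1}G=V_{>\phi}^{-1}\Big(\sum_{i=0}^m\CZ^{(i)}\Big)V_{>\phi}.
\]
Since \eqref{expand} is a finite sum, $(B^{-1}G)[v]=\CZ_\phi[v]$ for large $m$.

\smallskip\noindent\emph{Step 2: removing the subsheaf of high slope.}
By Lemma \ref{bounded} and Serre vanishing, for large $m$ every generated triple of class $v$ satisfies
\begin{equation}\label{serre}
\Ext^1(E_{>\phi},L\otimes\omega)=H^1(E_{>\phi}\otimes\omega^{-m})^\vee=0.
\end{equation}
Let $\Sigma$ be the monoid of classes of sheaves in $\CF\cap\CT_{>\phi}$. Then \eqref{serre} also holds for every generated triple whose class lies in $v-\Sigma$. Indeed, its direct sum with a suitable sheaf in $\CF\cap\CT_{>\phi}$, with zero Higgs field, is a generated triple of class $v$.

Consider such a triple, and let $P_2$ be the pair $L\to E/E_{>\phi}$. There is no nonzero map $E_{>\phi}\to(E/E_{>\phi})\otimes\omega$. Together with \eqref{serre} this gives
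\[
\Hom(E_{>\phi},C(P_2)\otimes\omega)=0.
\]
So the triple is an extension with unframed sub $E_{>\phi}$.

In any extension with unframed sub $E_1\in\CF\cap\CT_{>\phi}$ and framed torsion-free quotient $E_2$, the sheaf $E^\circ$ maps onto $E_2^\circ$. So the extension is generated if and only if the quotient is. If also $(E_2)_{>\phi}=0$, then necessarily $E_1=E_{>\phi}$. Proposition \ref{DT} now gives $G[v']=(BY)[v']$ for all $v'\in v-\Sigma$. As $B^{-1}$ is supported on $\Sigma$, we conclude that
\[
\CZ_\phi[v]=(B^{-1}G)[v]=Y[v]\qquad\text{for large }m.
\]

\smallskip\noindent\emph{Step 3: the chain.}
If $\CZ_\phi[v]\neq0$, there is thus a generated triple of class $v$ whose sheaf is torsion-free with slopes $\leq\phi$. The classes of its Harder--Narasimhan factors form a chain, provided the numbers \eqref{u} are nonnegative. If $-\kappa(j+1)\leq\phi$, then $u_j=b_j\geq0$ by Lemma \ref{major}. Otherwise $f_i\leq\phi<-\kappa i$ for $k<i\leq j$, so $u_j\geq u_k=\hgt(v)\geq0$. \qed

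\section{Proofs of the main results and numerical data}\label{sec4}

\subsection{Overview}
The rest of the argument is combinatorial. In this section we fix $(\beta,n)$ and write
\[
w=\deg\beta>0,\qquad v_0=e+\tau_{\beta,n},\qquad c=n+\frac{w^2}{2\kappa}-\frac w2.
\]
For $\BP^2$ one has $c=n+g-1$. Given a chain for $v_0$, apply Lemma \ref{abel} with $g_j=-\kappa j$. Using \eqref{ch2} and $\ch_2(\tau_{\beta,n})=-n-w/2$, we obtain
\begin{equation}\label{area}
\frac12\sum_{j\geq1}u_j+\sum_i\delta(\gamma_i)\leq c.
\end{equation}

\subsection{Proof of Theorem \ref{main}}
A polygon of rank $k$ is the same as a chain for $v_0$ that starts at $e_k$ and whose other vertices have positive height. By \eqref{ek}, its term in \eqref{formula} is $\Wt(e_k;\vec\gamma)$. For a polygon we have $u_j\geq\frac12$ whenever $0<j<k$. So \eqref{area} bounds $k$, the $u_j$ and hence the slopes, and the $\delta(\gamma_i)$. There are therefore finitely many polygons.

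Fix $\phi\ll0$, smaller than all their slopes. Put $\CZ_{\mu-}=V_{\geq\mu}^{-1}\CZ V_{\geq\mu}$ and $\CZ_{\infty-}=\CZ$. Then $\CZ_\mu=V_\mu\CZ_{\mu-}V_\mu^{-1}$. For a given $v$, formula \eqref{expand} shows that $\CZ_\mu[v]$ has finitely many jumps in the range $\mu>\phi$. Adding them up, we get for $\phi<\nu\leq\infty$
\begin{equation}\label{jump}
\CZ_{\nu-}[v]=\CZ_\phi[v]+\sum_{\phi<\mu<\nu}\ \sum_{\substack{l\geq1\\ \mu(\gamma_1)=\dots=\mu(\gamma_l)=\mu}}\Wt(v';\vec\gamma)\,\CZ_{\mu-}[v'],
\end{equation}
where $v'=v-\sum_i\gamma_i$.

Suppose that $\hgt(v)>0$ and $\hgt(v')\leq0$ in a term of \eqref{jump}. For fixed slope $\mu$, the right side of \eqref{height} is a strictly concave function of $r$. It is positive at $r=0$ and nonpositive at $r=\rk(v-v')$, so it is negative for all larger $r$. It also decreases with the slope. Hence subtracting further classes of slope $\geq\mu$ from $v'$ gives negative height. It follows that $\CZ_{\mu-}[v']=\CZ[v']$, which is given by \eqref{low}.

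Start with $\CZ_{\infty-}[v_0]=\PT_{\beta,n}$, and apply \eqref{jump} repeatedly to each term with $\hgt(v')>0$. The process stops, because the level increases at each step and is bounded by \eqref{height}. Two kinds of terms remain. The terms that end at some $e_k$ are the $\Wt(e_k;\vec\gamma)$, one for each polygon. Here the vertices inside a block of equal slopes have positive height by concavity.

Every other term is a multiple of some $\CZ_\phi[v']$, where $v'$ is joined to $v_0$ by classes of slopes $>\phi$ through vertices of positive height, $v'$ included. We claim that $\CZ_\phi[v']=0$. Otherwise Theorem \ref{vanish} gives a chain for $v'$ with slopes $\leq\phi$, and concatenation gives a chain for $v_0$. Let $k'$ be the level of $v'$. Then $u_j\geq1$ for $j\leq k'$, so $k'\leq2c$ by \eqref{area}. Using \eqref{area} again,
\[
2c\geq u_{k'+1}=u_{k'}-f_{k'+1}-\kappa(k'+1)>-\phi-\kappa(2c+1).
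\]
This is impossible for $\phi\ll0$. \qed

\subsection{Proof of Corollary \ref{plane}}\label{norm}
We first explain how \eqref{GVPT} is read off from \cite{Z1}. Let $K_{d,n}$ be the direct image of $\varphi_{\mathfrak X}$ from the stable pair space to the space of plane curves. By \cite[Theorem 1.1]{Z1}, the support of each simple constituent of its perverse cohomology contains reduced curves. Over the reduced curves the pair space is smooth and $\varphi_{\mathfrak X}$ is constant. So $K_{d,n}$ is pure of weight zero, and $\PT_{d,n}=\sum_i\dim H^i(K_{d,n})t^i$.

Let $\mathbb V$ be the local system $H^1$ of smooth plane curves. Then \cite[Theorem 1.4]{Z1} identifies $\bigoplus q^nQ^dK_{d,n}[-n]$ with the graded symmetric algebra, for addition of curves, on
\[
\bigoplus_{d\geq1}\ \bigoplus_{i,a,b\geq0}q^{i+a+b+1-g}Q^d\,\mathrm{IC}(\wedge^i\mathbb V)[g-1-i-2b].
\]
By \cite{MS}, $\mathrm{IC}(\wedge^i\mathbb V)$ has Poincar\'e polynomial $\sum_jn_d^{i,j}t^{j-N}$. Since $M_{d,\chi}$ has no odd cohomology, the generators of curve degree $d$ have parity $d$. Taking cohomology and replacing $q$ by $q/t$ gives \eqref{GVPT}. The first assertion of the corollary now follows from Theorem \ref{main}.

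A polygon of rank one is the class of $I_Z(d)\otimes\omega$, where $Z$ has length $\ell=n+g-1$. Let $p_\ell$ be its invariant $\VW$, the centered Poincar\'e polynomial of $\mathrm{Hilb}^\ell(\BP^2)$. Then
\[
Z_d^{(1)}=q^{1-g}\sum_{\ell\geq0}[N+1-\ell]\,p_\ell\,q^\ell,\qquad
[N+1-\ell]=\frac{t^{\ell-N}}{1-t^2}+\frac{t^{N-\ell}}{1-t^{-2}}.
\]
G\"ottsche's formula \cite{Go} says that
\[
\sum_{\ell}p_\ell\,(qt)^\ell=\prod_{i\geq1}\frac1{(1-q^it^{i-2})(1-q^it^i)(1-q^it^{i+2})}=\frac{(1-t^2)H(q,t)}{(1-qt)(1-q/t)}.
\]
As $p_\ell$ is invariant under $t\mapsto t^{-1}$, the second assertion follows. \qed

\subsection{A recursion in bounded rank}
Fix $r\geq1$, and put
\[
\gamma=\sigma_r+\tau_{\beta,n},\qquad \mu=\mu(\gamma)=\frac wr-\frac{\kappa(r+1)}2.
\]
A direct calculation gives
\begin{equation}\label{delta}
\delta(\gamma)=n+\frac{w^2}{2\kappa r}-\frac{wr}2-\frac{\kappa(r^3-r)}{24}.
\end{equation}

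\begin{prop}\label{cut}
Assume one of the following:
\begin{enumerate}
\item[(i)] $\delta(\gamma)<0$, and $\epsilon=0$;
\item[(ii)] $\delta(\gamma)\geq0$, $\mu\geq\kappa\delta(\gamma)+1$, and $\epsilon=1$.
\end{enumerate}
Put $\phi=\mu-\epsilon/r$. Then
\begin{equation}\label{rec}
\PT_{\beta,n}=\sum_{l\geq1}(-1)^{l-1}\sum_{\mu(\gamma_1)\geq\dots\geq\mu(\gamma_l)>\phi}\Wt(v';\vec\gamma)\,\PT_{\beta',n'}.
\end{equation}
Here $k=\sum_i\rk\gamma_i$, and $(\beta',n')$ is defined by
\[
v'=v_0-\sum_i\gamma_i=e_k+\tau_{\beta',n'}\otimes\omega^k.
\]
Every nonzero term satisfies
\begin{equation}\label{rankbound}
0\leq\deg\beta'<(r-k)\Big(\frac wr+\frac{\kappa k}2\Big)+\frac{\epsilon k}r.
\end{equation}
\end{prop}

\begin{proof}
The inequality \eqref{rankbound} follows from \eqref{height}. By \eqref{expand}, it remains to show that $\CZ_\phi[v_0]=0$. If not, Theorem \ref{vanish} gives a chain for $v_0$ with $m>r$ and all $f_j\leq\phi$. We compare it with the decreasing sequence
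\[
(g_1,\dots,g_m)=\big(\underbrace{\phi,\dots,\phi}_{r},\ \epsilon-\kappa(r+1),\ -\kappa(r+2),\ \dots,\ -\kappa m\big).
\]
The two sequences have the same sum, so $b_0=0$ in Lemma \ref{abel}. For $j\leq r$ we have $b_j=\sum_{i\leq j}(\phi-f_i)\geq0$, and for $j>r$ we have $b_j=u_j\geq0$. Hence $\sum f_j^2\leq\sum g_j^2$. By \eqref{ch2} this gives $\ch_2(\gamma)\leq r\phi^2/2\kappa$, that is,
\[
\delta(\gamma)\geq\frac{r(\mu^2-\phi^2)}{2\kappa}=\epsilon\,\frac{2\mu-1/r}{2\kappa}.
\]
This contradicts (i) and (ii) alike.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lowrank}]
Here $\kappa=9$ and $w=3d$. We may take the least $r\geq2$ with $d\leq3r^2$. Then $d\geq3r(r-1)/2$, which means $\mu\geq-9$. For $n\leq1$, formula \eqref{delta} gives
\[
\delta(\gamma)\leq1-\tfrac38(r^3-r)<0,
\]
so Proposition \ref{cut}(i) applies. In \eqref{rec} we have $k<r$ by \eqref{rankbound}. All slopes exceed $-9$, so $\deg\beta'<w$ by \eqref{height}. Thus \eqref{rec} computes $\PT_{d,n}$ for all $n\leq1$ from the stated input. By \eqref{GVPT} this gives the $n_d^{i,j}$ with $i\leq g$. The others follow from the relative Hard Lefschetz symmetry $n_d^{i,j}=n_d^{2g-i,j}$.
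\end{proof}

\begin{proof}[Proof of Theorem \ref{converse}]
We use induction on $r=\rk\gamma$, and may assume $\delta(\gamma)\geq0$. Twisting by a power of $\omega$ changes neither $\VW(\gamma)$ nor $\delta(\gamma)$. So we may assume $\mu\geq\kappa\delta(\gamma)+1$. Define $(\beta,n)$ by $\gamma=\sigma_r+\tau_{\beta,n}$. Then $w\geq2r$, and Proposition \ref{cut}(ii) applies.

By \eqref{rankbound}, every term of \eqref{rec} has $k\leq r$, and $k=r$ forces $v'=e_r$. So the only term involving a class of rank $r$ is $[\chi(\omega^r,\gamma)]\VW(\gamma)$, and all other classes have smaller rank. With $\mu'=\mu+\kappa r$, Riemann--Roch gives
\[
\chi(\omega^r,\gamma)=r+\frac{r\mu'}2+\frac{r\mu'^2}{2\kappa}-\delta(\gamma)>2\mu-\delta(\gamma)>0.
\]
We can therefore solve \eqref{rec} for $\VW(\gamma)$. The assertion for $\BP^2$ follows from \eqref{GVPT} and Corollary \ref{plane}.
\end{proof}

\subsection{Numerical data}
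We end with two checks on $\BP^2$. They are not used in the proofs.

For $d=1$ one has $\PT_{1,n}=[3][n]$. At $t=1$, the terms of \eqref{formula} are as follows.
\begin{center}
\begin{tabular}{||c|rrrrrrr||}
\hline
$n$&1&2&3&4&5&6&7\\
\hline
rank 1&3&6&9&0&$-51$&$-216$&$-663$\\
rank 2&0&0&0&12&66&234&636\\
rank 3&0&0&0&0&0&0&48\\
\hline
total&3&6&9&12&15&18&21\\
\hline
\end{tabular}
\end{center}
For instance, let $n=5$. After twisting by $\omega^{-2}$, the polygons of rank two are
\[
(I_p(1),\CO(3)),\quad(\CO(1),I_p(3)),\quad(\CO(2),\CO(2)),\quad(\CO(2)^{\oplus2}),
\]
and the last class has $\VW=-1/(2[2])$. Theorem \ref{main} then reads
\[
[3][5]=-p_4+[2][3][4]+[3]^3+\frac{[6]^2}2-\frac{[12]}{2[2]}.
\]
This holds, as the even Betti numbers of $\mathrm{Hilb}^4(\BP^2)$ are $1,2,6,10,13,10,6,2,1$.

For $d=4$ and $n\leq1$, the recursion \eqref{rec} with $r=2$ gives $\PT_{4,\ell-2}=[15-\ell]p_\ell$. The middle row of $F_4$ is therefore
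\[
\sum_jn_4^{3,j}t^{j-14}=[12]p_3-[2][13]p_2+[14]p_1-[3][10].
\]
Its coefficients for $j=1,3,\dots,27$ are
\[
1,2,3,3,4,4,4,4,4,4,3,3,2,1,
\]
in agreement with the computation from the cohomology ring of $M_{4,1}$ in \cite{KPS}.

\end{document}
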